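# The 5/3-Lévy heat peak of a noisy anharmonic chain at low temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study energy transport in the Fermi–Pasta–Ulam–Tsingou chain with a general asymmetric potential and conservative exchange noise. At low temperature $T$, for wave numbers of order $T^2$ and times of order $T^{-3}$, we prove that the energy correlation converges to $\mathrm e^{-t\psi(q)}$. The exponent $\psi$ is determined by the current correlation of the stationary KPZ equation. It crosses over from the harmonic law $|q|^{3/2}$ to $|q|^{5/3}$, with an explicit amplitude that does not depend on the noise. This gives the $5/3$-Lévy heat peak and the Green–Kubo exponent $1/3$ predicted by nonlinear fluctuating hydrodynamics, with the limit $T\to0$ taken before $q\to0$.

## 1 Introduction and main results

Nonlinear fluctuating hydrodynamics (NLFHD) [4, 22] describes the long time behaviour of one-dimensional systems with several conservation laws. It was formulated for chains of anharmonic oscillators, where it predicts three peaks in the equilibrium correlations. Two sound peaks broaden as $t^{2/3}$ and follow the Kardar–Parisi–Zhang (KPZ) scaling function. Between them, a heat peak broadens as $t^{3/5}$ and follows the symmetric $5/3$-stable (Lévy) law. The Green–Kubo integral for the thermal conductivity diverges with exponent $1/3$. We refer to [20] for a recent review.

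Rigorous confirmations concern mostly the KPZ modes. Chen, de Gier, Hiki, Sasamoto and Usui [11] obtained the predicted product of a Tracy–Widom and a Gaussian law in the integrable Arndt–Heinzel–Rittenberg model. Ferrari and Gernholt [13] proved decoupling for the two-species TASEP. For weakly anharmonic chains with noise, the sound modes have been shown to converge to the stochastic Burgers equation [14, 16].

The heat peak poses a different problem. It has no self-interaction and is broadened by the sound modes. One must therefore control the nonlinear dynamics of sound together with its coupling to a second mode over much longer times. For the harmonic chain with noise, the Green–Kubo exponent is $1/2$ [3] and the heat peak is $3/2$-stable [6, 18]. This law persists under sufficiently weak anharmonicity [7, 14]. For a chain with exponential potential, the Green–Kubo exponent lies between $1/4$ and $1/2$ [5]. To our knowledge, the $5/3$ law has not been derived from any microscopic model.

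In this paper we derive it for a non-integrable chain with three conservation laws at low temperature. We also determine the whole crossover from the harmonic law.

### 1.1 The anharmonic chain

Let $V$ be smooth, with each derivative of at most polynomial growth, and assume
$$V(r)=\tfrac12r^2+\tfrac\alpha3r^3+O(r^4)\quad(r\to0),\qquad \inf_{r\ne0}V(r)/r^2>0 .$$
An example is $\frac12r^2+\frac\alpha3r^3+\frac{\alpha'}4r^4$ with $\alpha'>2\alpha^2/9$. Stretches $r_x$ and momenta $p_x$, for $x\in\mathbb Z_N$, evolve by
$$\dot r_x=p_{x+1}-p_x,\qquad \dot p_x=V'(r_x)-V'(r_{x-1}).$$
In addition, each pair $p_x,p_{x+1}$ and each pair $r_x,r_{x+1}$ is exchanged independently at a fixed rate $\nu>0$. Stretch, momentum and energy are conserved. The chain starts from the invariant product measure proportional to $\exp\big(-T^{-1}\sum_x(p_x^2/2+V(r_x))\big)$.

This measure has zero pressure, so the heat mode is the energy itself. For $k\in\frac{2\pi}N\mathbb Z$ with $0<|k|<\pi$, set
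$$E_k=\sum_x\Big(\mathrm e^{\mathrm ikx}\,\tfrac12p_x^2+\mathrm e^{\mathrm ik(x+1/2)}V(r_x)\Big),\qquad \Phi(k,t)=\frac{\mathbb E\big[E_k(t)\overline{E_k(0)}\big]}{\mathbb E|E_k|^2}.$$
Thus $\Phi$ is the Fourier transform of the normalised energy correlation. With $\mathcal J=-\frac12\sum_xp_x(V'(r_x)+V'(r_{x-1}))$ the total Hamiltonian energy current, the Green–Kubo integral is
$$\Lambda(\lambda)=\frac1{NT^2}\int_0^\infty \mathrm e^{-\lambda t}\,\mathbb E[\mathcal J(t)\mathcal J(0)]\,\mathrm dt .$$

### 1.2 The Burgers current correlation

Let $u$ be the stationary Hopf–Cole solution of
$$\partial_tu=D\,\partial_x^2u+\beta\,\partial_x(u^2)+\sqrt{2D}\,\partial_x\dot W,$$
so that $u(t,\cdot)$ is a unit white noise. Its two-point function is a probability measure $S_t(\mathrm dx)$ [2]. Write $\sigma^2(t)=\int x^2S_t(\mathrm dx)$. For $\beta\neq0$ and $\operatorname{Re}\zeta>0$, define $m$ by
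$$D+\beta^2m(\zeta;D,\beta)=\frac{\zeta^2}2\int_0^\infty \mathrm e^{-\zeta t}\sigma^2(t)\,\mathrm dt,\tag{1.1}$$
and put $m(\zeta;D,0)=(2D\zeta)^{-1/2}$. Formally, $m$ is the Laplace transform of the total correlation of the current $u^2$.

Let $f_{\rm KPZ}$ be the stationary KPZ scaling function, and $\mu_2=\int x^2f_{\rm KPZ}(x)\,\mathrm dx=0.5105\ldots$ [21].

**Proposition 1.1.** *For $D>0$, the function $m$ extends continuously to $\{\operatorname{Re}\zeta\ge0,\ \zeta\ne0,\ \beta\in\mathbb R\}$, and $\operatorname{Re}m>0$. In the closed half-plane, $m\sim(2D\zeta)^{-1/2}$ as $\zeta\to\infty$. If $\beta\neq0$, then*
$$m(\zeta;D,\beta)\sim2\,\Gamma(\tfrac73)\,\mu_2\,|\beta|^{-2/3}\zeta^{-1/3}\qquad(\zeta\to0).\tag{1.2}$$

### 1.3 Limiting correlation and nonlinear fluctuating hydrodynamics

**Theorem 1.2.** *Let $N,k,T$ vary so that $k\to0$ and $T|k|^{-1/2}\to\tau\in[0,\infty)$. Then, locally uniformly in $t\ge0$,*
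$$\Phi\big(k,t|k|^{-3/2}\big)\longrightarrow\exp\Big(-\tfrac t2\operatorname{Re}m\big(\mathrm i;\nu,\alpha\sqrt{\tau/8}\big)\Big).$$

**Theorem 1.3.** *Let $\lambda\to0$, $N\sqrt\lambda\to\infty$ and $T\lambda^{-1/2}\to\tau\in[0,\infty)$. Then*
$$\sqrt\lambda\,\Lambda(\lambda)\longrightarrow\tfrac12\,m\big(1;\nu,\alpha\sqrt{\tau/8}\big).$$

The case $\tau=0$ gives the harmonic laws. Large $\tau$ gives the predictions of NLFHD.

**Corollary 1.4.** *Let $\alpha\ne0$. If $T\to0$ and $k/T^2\to q\ne0$, then*
$$\Phi(k,tT^{-3})\to \mathrm e^{-t\psi(q)},\qquad \psi(q)=\tfrac12q^2\operatorname{Re}m\big(\mathrm i|q|;\nu,\alpha/\sqrt8\big).$$
*As $|q|\to\infty$ we have $\psi(q)\sim|q|^{3/2}/(4\sqrt\nu)$. At the other end,*
$$\lim_{q\to0}\ \lim_{T\to0}\ \Phi\Big(k,\frac t{W_T(k)}\Big)=\mathrm e^{-t},\qquad W_T(k)=\sqrt3\,\Gamma(\tfrac73)\,\mu_2\,\frac{|k|^{5/3}}{(\alpha^2T)^{1/3}}.\tag{1.3}$$
*Moreover, with $\lambda=\zeta T^2$ and $NT\to\infty$,*
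$$\lim_{\zeta\downarrow0}\ \lim_{T\to0}\ (\alpha^2T\lambda)^{1/3}\Lambda(\lambda)=2\,\Gamma(\tfrac73)\,\mu_2.\tag{1.4}$$

Equation (1.3) says that the heat peak is the symmetric $5/3$-stable law. The noise rate $\nu$ has dropped out of (1.3) and (1.4).

The result also fixes the amplitude. The mode-coupling formula of [22] factorises a four-point function, which amounts to replacing $\frac89\mu_2=0.4538\ldots$ by $\int f_{\rm KPZ}^2=0.3898\ldots$. We find the unfactorised value, which comes from using the exact KPZ current correlation as proposed in [4].

The order of limits in (1.3) and (1.4) is a real restriction: we do not prove the $5/3$ law at fixed $T>0$. The proof also uses the noise on both momenta and stretches.

The scales arise as follows. Sound crosses one wavelength of the heat mode in time $|k|^{-1}$. The sound fluctuations that relax in this time have wavelength $|k|^{-1/2}$, and they become nonlinear when this wavelength reaches $T^{-1}$. The heat mode therefore probes the Burgers dynamics at a purely imaginary frequency. Both the convergence and the asymptotics (1.2) are thus needed on the boundary of the half-plane where (1.1) makes sense.

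Section 2 solves a hierarchy of equations for the Burgers resolvent up to this boundary. Sections 3 and 4 show that correlations of the chain converge to its solution. Section 5 proves the theorems, and Appendix A identifies the hierarchy with (1.1).

## 2 The Burgers hierarchy

The hierarchy below is the chaos expansion of the resolvent equation, as used in [15, 19]. We treat it as a system of partial differential equations.

Let $X_n$ be $\mathbb R^n$ modulo simultaneous translations, with measure $\mathrm dx_2\cdots\mathrm dx_n$ at $x_1=0$. Let $\nabla=(\partial_1,\dots,\partial_n)$. For $G$ on $X_{n+1}$ and $f$ on $X_n$, set
$$\operatorname{tr}G(x_1,\dots,x_n)=G(x_1,x_1,x_2,\dots,x_n),\qquad B_n(f,G)=\int_{X_n}\partial_1f\,\operatorname{tr}G ,$$
with $B_1=0$. A sequence $(U_n)_{n\ge2}$ of symmetric functions in $H^1_{\rm loc}(X_n)$ is *admissible* if
$$\sum_nd_n^2<\infty,\qquad d_n^2=\|\nabla U_n\|^2/n!.$$
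The hierarchy is the requirement that, for all $n\ge2$ and all symmetric $f\in C_c^\infty(X_n)$,
$$\zeta\!\int fU_n+D\!\int\nabla f\cdot\nabla U_n+n\beta B_n(f,U_{n+1})-n(n-1)\beta B_{n-1}(U_{n-1},f)=2f(0)\mathbf 1_{n=2}.\tag{2.1}$$
The parameters range over $\mathcal P=\{\operatorname{Re}\zeta\ge0,\ \zeta\ne0,\ \operatorname{Re}D>0,\ \beta\in\mathbb R\}$.

### 2.1 Existence and uniqueness

**Lemma 2.1.** *For symmetric $f$ and $G$,*
$$|B_n(f,G)|\le n^{-3/4}\|\nabla f\|\,\|G\|^{1/2}\|\nabla G\|^{1/2}.$$
*If $f\in C_c^\infty$, $G\in H^1_{\rm loc}$ and $\nabla G\in L^2$, then also*
$$|B_n(f,G)|\le3n^{-3/4}\|f\|^{1/2}\|\nabla f\|^{1/2}\|\nabla G\|.$$

*Proof.* By symmetry $\|\partial_1f\|=n^{-1/2}\|\nabla f\|$, and similarly for $G$. The first bound follows from $\|\operatorname{tr}G\|^2\le\|G\|\|\partial_2G\|$. For the second, write
$$\operatorname{tr}G=\frac1\ell\int_0^\ell G(x_1,x_1+y,\dots)\,\mathrm dy-\int_0^\ell\Big(1-\frac y\ell\Big)\partial_2G(x_1,x_1+y,\dots)\,\mathrm dy .$$
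Integrating the first term by parts in $x_1$ gives $|B_n|\le(2\ell^{-1/2}\|f\|+\ell^{1/2}\|\partial_1f\|)\|\partial_1G\|$. Choose $\ell=\|f\|/\|\partial_1f\|$. ∎

**Proposition 2.2.** *On $\mathcal P$, (2.1) has exactly one admissible solution. The value $U_2(0)$ is continuous on $\mathcal P$, analytic in $(\zeta,D)$ for $\operatorname{Re}\zeta>0$, and has positive real part.*

*Proof.* Constants are locally uniform on $\mathcal P$.

*(i) An a priori bound.* Let $U$ be an admissible solution. In Lemma 2.1 use the second bound for $B_n$ and the first for $B_{n-1}$. Since $\zeta\ne0$, (2.1) shows that $U_n\in H^{-1}$. Together with $\nabla U_n\in L^2$ this gives $U_n\in H^1$, so we may take $f=\overline{U_n}/n!$.

Put $y_n^2=\|U_n\|^2/n!$ and $\bar d_n=d_{n-1}+d_n+d_{n+1}+\mathbf 1_{n=2}$, with $d_1=0$. We obtain
$$|\zeta|\,y_n^2\le|D|\,d_n^2+Cn^{3/4}\,\bar d_n\,(y_nd_n)^{1/2},$$
and hence
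$$y_n\le C\sqrt n\;\bar d_n.\tag{2.2}$$

*(ii) Uniqueness.* Let $U$ be the difference of two admissible solutions. It also satisfies (2.2). Put $\mathcal F_n=\beta B_n(\overline{U_n},U_{n+1})/(n-1)!$. With $f=\overline{U_n}/n!$, the two $B$ terms in (2.1) equal $\mathcal F_n-\overline{\mathcal F_{n-1}}$. Summing real parts and using Lemma 2.1 and (2.2),
$$\operatorname{Re}D\sum_{l\le n}d_l^2\le|\mathcal F_n|\le Cn^{3/4}d_n(y_{n+1}d_{n+1})^{1/2}\le Cn\,\bar d_{n+1}^{\,2}.$$
Since $\sum\bar d_n^{\,2}<\infty$ and $\sum1/n=\infty$, the right side tends to zero along a subsequence. Thus $\nabla U=0$, and $U=0$. This is a borderline case of the graded sector argument; compare [17].

*(iii) Existence.* For $\operatorname{Re}\zeta>0$, set $U_n=0$ for $n>n_*$ and keep the equations with $n\le n_*$. By the Lax–Milgram theorem this system has a solution in $\bigoplus H^1$, analytic in $(\zeta,D)$. It satisfies (2.2), and
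$$\operatorname{Re}D\sum_nd_n^2\le\operatorname{Re}U_2(0)\le C(y_2d_2)^{1/2}\le C\Big(1+\big(\textstyle\sum_nd_n^2\big)^{1/2}\Big).$$
So $\sum d_n^2$ and each $\|U_n\|_{H^1}$ are bounded, locally uniformly on $\mathcal P$ and uniformly in $n_*$.

Each term of (2.1) is weakly continuous in $U$, and so is $U_2(0)$. Weak limits give a solution at every point of $\mathcal P$, with the same bounds. Uniqueness then gives continuity, and Vitali's theorem gives analyticity. Finally, $\operatorname{Re}U_2(0)\ge\operatorname{Re}D\sum d_n^2>0$. ∎

From now on $m(\zeta;D,\beta)$ denotes $U_2(0)$. Lemma A.1 shows that this agrees with (1.1). For $\beta=0$ the solution is $U_2(x)=(2D\zeta)^{-1/2}\exp(-|x_1-x_2|\sqrt{\zeta/2D})$, with $U_n=0$ for $n\geq3$.

### 2.2 Proof of Proposition 1.1

The substitutions $U_n\mapsto\ell^{n/2}U_n(\ell\,\cdot)$, $U\mapsto\ell U$ and $U_n\mapsto(-1)^nU_n$ give, for $\ell>0$,
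$$m(\zeta;D,\beta)=\ell\,m(\zeta;\ell^2D,\ell^{3/2}\beta)=\ell\,m(\ell\zeta;\ell D,\ell\beta)=m(\zeta;D,-\beta).\tag{2.3}$$
In particular,
$$m(\zeta;D,\beta)=|\zeta|^{-1/2}m\big(\zeta/|\zeta|;D,\beta|\zeta|^{-1/4}\big).\tag{2.4}$$
By continuity in $\beta$, this gives the behaviour as $\zeta\to\infty$.

For small $\zeta$ we rotate the viscosity into the complex plane, in the spirit of dilation analyticity [1]. Put $F(z)=m(1;z,\beta)$ for $\operatorname{Re}z>0$. For $\zeta,D>0$, (2.3) gives
$$m(\zeta;D,\beta)=\zeta^{-1/3}F(D\zeta^{1/3}).$$
Both sides are analytic for $\operatorname{Re}\zeta>0$ and continuous up to the imaginary axis. The identity therefore holds on the closed half-plane without the origin.

By Lemma A.2, $F(z)\to2\Gamma(\frac73)\mu_2|\beta|^{-2/3}$ as $z\downarrow0$ along the real axis. Since $\operatorname{Re}F>0$, the functions $1/(1+F(\ell z))$ are uniformly bounded. By Vitali's theorem the same limit holds uniformly for $|\arg z|\le\pi/6$. This is (1.2). ∎

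## 3 Asymptotics: preparations

### 3.1 Scaling limit

We interleave momenta and stretches, as in [8]. Put $\gamma=\sqrt T$, $M=2N$, and
$$\eta_{2x}=p_x/\gamma,\qquad\eta_{2x+1}=r_x/\gamma.$$
Let $V_j(\eta)=\eta^2/2$ for even $j$ and $V_j(\eta)=V(\gamma\eta)/\gamma^2$ for odd $j$. The $\eta_j$, $j\in\mathbb Z_M$, are independent with densities proportional to $\mathrm e^{-V_j}$. Define
$$\bar\eta_j=\eta_j-\mathbb E\eta_j,\quad \xi_j=V_j'(\eta_j),\quad e_j=V_j(\eta_j)-\mathbb EV_j(\eta_j),\quad J_j=\xi_j\xi_{j+1}.$$
Integration by parts gives $\mathbb E\xi_j=0$ and $\mathbb E\xi_j\bar\eta_j=1$.

The generator is $L=A+\mathcal S$. Here $A$ is the Hamiltonian derivation,
$$A\eta_j=\xi_{j+1}-\xi_{j-1},\qquad Ae_j=J_j-J_{j-1},\tag{3.1}$$
and $\mathcal SF=\nu\sum_l(F\circ\sigma_l-F)$, where $\sigma_l$ exchanges the sites $l$ and $l+2$. The operator $A$ generates a unitary group on $L^2$, and $\mathcal S$ is bounded and symmetric. Hence $L^*=-A+\mathcal S$. Inner products are linear in the second argument, and $\mathcal D(F)=-\langle F,\mathcal SF\rangle$.

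The reflection $(R\eta)_j=-(-1)^j\eta_{-j}$ preserves the measure and the dynamics. So the antiunitary map $\Theta F=\overline{F\circ R}$ commutes with $L$ and $L^*$.

We work along a sequence for which
$$\epsilon\to0,\qquad\epsilon M\to\infty,\qquad\gamma=O(\epsilon^{1/2}),\qquad\alpha\gamma\epsilon^{-1/2}\to\beta.$$
The wave number is $\kappa=\omega\epsilon^2\in\frac{2\pi}M\mathbb Z$, with $\omega\in\{0,1\}$. For a sequence $(b_j)$ we write $\hat b=M^{-1/2}\sum_j\mathrm e^{\mathrm i\kappa j}b_j$.

We use three classes of functions.

- A *site observable* $b_j$ is a smooth function of $\eta_j$ that depends on $j$ only through its parity. It is required to have an asymptotic expansion in powers of $\gamma$, with polynomial coefficients, valid in every $L^p$.
- A *local observable* is a finite sum of products of site observables at fixed displacements from $j$.
- A *monomial* is a product of one or more centred site observables at distinct sites.

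By Taylor's formula and Laplace's method, $\bar\eta,\xi,e$ are site observables, and the class is closed under products and centring. Every local observable is its mean plus a sum of monomials. Monomials on different sets of sites are orthogonal.

Both theorems follow from one statement about a sequence $h\in L^2$ with the following properties.

**(H1)** $\mathbb Eh=0$, $\|h\|=O(1)$ and $\mathcal D(h)=O(\epsilon^3)$. Increasing all site indices by two multiplies $h$ by $\mathrm e^{-2\mathrm i\kappa}$. Also $\Theta h=\chi h$ with $\chi=\pm1$.

**(H2)** There are $\zeta\ge0$ and $c\in\mathbb C$, with $\zeta+2\mathrm i\omega\ne0$, and a sequence $c_\epsilon\to c$, such that for every smooth $F$ with polynomially bounded derivatives,
$$\langle h,LF\rangle=\epsilon^2\big(\zeta\langle h,F\rangle-c_\epsilon\langle\hat J,F\rangle\big)+O(\epsilon^3)\|F-\mathbb EF\|.$$

**(H3)** $\langle h,\hat b\rangle\to0$ for every centred site observable $b$.

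**Proposition 3.1.** *Under (H1)–(H3), with $m=m(\zeta+2\mathrm i\omega;4\nu,\beta)$,*
$$\epsilon^{-1}\langle h,\hat J\rangle\longrightarrow cm-\chi\,\overline{cm}.$$

The proof occupies the rest of this section and Section 4. It suffices to prove the convergence along a subsequence of any given subsequence.

### 3.2 Correlation kernels

Fix centred site observables $b^1,\dots,b^n$, with $n\ge2$. For distinct integers $j_1,\dots,j_n$ with mean $\bar\jmath$ and diameter $O(1/\epsilon)$, define
$$K(j)=M^{1/2}\epsilon^{-n/2}\,\mathrm e^{\mathrm i\kappa\bar\jmath}\,\langle h,b^1_{j_1}\cdots b^n_{j_n}\rangle.\tag{3.2}$$
This is invariant under $j\mapsto j+(2,\dots,2)$. Fixing the parities $\pi\in\{0,1\}^n$ of the indices gives a function $K_\pi$ of $\epsilon j$, defined on a lattice of mesh $2\epsilon$ in $X_n$.

Sums over tuples are always taken modulo the simultaneous shift by $M$. Bessel's inequality, applied to $h$ and to each $h\circ\sigma_l-h$, gives
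$$\begin{aligned}\frac{\epsilon^{n-1}}M\sum_j|K(j)|^2&\le C\epsilon^{-1}\|h\|^2,\\ \frac{\epsilon^{n-1}}M\sum_{j,l}\frac{|K(\sigma_lj)-K(j)|^2}{\epsilon^2}&\le C\big(\epsilon^{-3}\mathcal D(h)+\epsilon\|h\|^2\big).\end{aligned}\tag{3.3}$$
The last term comes from the phase. The sums run over diameters at most $\ell/\epsilon$, and $C$ does not depend on $\ell$. For $n=2$ and $b^1=b^2=\xi$, the one-dimensional Sobolev inequality gives
$$\epsilon^{-2}|\langle h,\hat J\rangle|^2\le C\big(\epsilon^{-1}\|h\|^2+\epsilon^{-3}\mathcal D(h)\big).\tag{3.4}$$
These estimates use only the behaviour of $h$ under shifts.

**Lemma 3.2.** *Assume (H1). Along a subsequence there are constants $z_\pi=o(\epsilon^{-1/2})$ and functions $G_\pi\in H^1_{\rm loc}(X_n)$, with $\nabla G_\pi\in L^2$, such that $K_\pi-z_\pi\to G_\pi$ in $L^2_{\rm loc}$. For fixed $d$, the restriction of $K_\pi-z_\pi$ to $j_2=j_1+d$ converges to $\operatorname{tr}G_\pi$ in $L^2_{\rm loc}$.*

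*Proof.* Extend $K_\pi$ to tuples with coinciding indices by using its value at a nearby tuple of distinct indices. Two such nearby tuples with the same parities are joined by a bounded number of exchanges. By (3.3), on any ball the discrete $L^2$ norm of $K_\pi$ is at most $C\epsilon^{-1/2}$, and that of its difference quotients is at most $C$. The constant does not depend on the ball.

Let $z_\pi$ be the mean of $K_\pi$ over the unit ball. The Poincaré and Rellich theorems, applied to the multilinear interpolation, give $G_\pi$. The restriction to a hyperplane differs from the average over a slab of width $\delta$ by $O(\delta^{1/2})$ in $L^2_{\rm loc}$. The same holds for $G_\pi$, so the traces converge.

Finally, let $z_*$ be a limit point of the bounded sequence $\epsilon^{1/2}z_\pi$. Then $\epsilon^{1/2}K_\pi\to z_*$ locally along a subsequence. Hence $|z_*|^2$ times the volume of any ball is at most $C$, and $z_*=0$. ∎

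For $b^1=\dots=b^n=\bar\eta$ and $I\subset\{1,\dots,n\}$, define
$$G^I_n=2^{-n}\sum_\pi(-1)^{\sum_{i\in I}\pi_i}G_\pi,$$
and define $z_n^I$ in the same way. Indices in $I$ describe one sound mode and the remaining indices the other. We abbreviate $G_n=G_n^\emptyset$ and $z_n=z_n^\emptyset$.

The sequence $(G_n)$ is admissible. Indeed, $G_n$ is symmetric because $K$ is. The monomials in $\bar\eta$ are mutually orthogonal with norms tending to one, and each appears $n!$ times among the tuples. Apply Bessel's inequality to all degrees $n\le n_*$ at once, and use lower semicontinuity away from the diagonals. This bounds $\sum_{n\le n_*}\|\nabla G_n\|^2/n!$ by $C\limsup\epsilon^{-3}\mathcal D(h)$, with $C$ independent of $n_*$.

Call a sequence $F$ *tame* if, up to an additive constant, it is a linear combination of monomials such that:

- the monomials have bounded degree and diameter $O(1/\epsilon)$;
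- their factors come from a fixed finite set;
- the sum of the squared moduli of the coefficients is bounded.

Call it *pinned* if, in addition, each monomial has two sites at bounded distance. We write $\mathcal R$ for an unspecified tame sequence. Both $\|\mathcal R-\mathbb E\mathcal R\|$ and $\mathcal D(\mathcal R)$ are bounded. Put
$$\mathcal G(F)=\epsilon^{-1/2}\langle h,F\rangle,\qquad F\approx F'\iff\mathcal G(F-F')\to0 .$$

**Lemma 3.3.** *Assume (H1). If $F$ is pinned, then $F\approx0$. If $F$ is tame and has no one-site monomials, then $\langle h,F\rangle\to0$. Under (H3) this holds for every tame $F$, so that $\epsilon^{1/2}\mathcal R\approx0$.*

*Proof.* By Cauchy–Schwarz it suffices to bound $\sum|\langle h,\text{monomial}\rangle|^2$. For degree $n\ge2$ this is at most $C\epsilon\sum_\pi\|K_\pi\|^2$, with norms taken on a fixed ball. It is $o(1)$ by Lemma 3.2. For pinned monomials it is at most $C\epsilon^2$ times the squared norms of finitely many hyperplane restrictions, hence $o(\epsilon)$. For one-site monomials, shift covariance reduces it to (H3) on the two sublattices. ∎

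### 3.3 Wick polynomials

Let $\phi=\bar\eta+O(\gamma)$ be a centred site observable. Let $\mathsf H_r$ be the Hermite polynomials, so that $\mathsf H_r'=r\mathsf H_{r-1}$ and $x\mathsf H_r=\mathsf H_{r+1}+r\mathsf H_{r-1}$. Define
$${:}\phi_{j_1}\cdots\phi_{j_n}{:}=\prod_l\mathsf H_{r_l}(\phi_l),\qquad r_l=\#\{i:j_i=l\}.$$
Then $\mathbb E\mathsf H_r(\phi_l)=O(\gamma)$ for $r\ge1$, and
$$\begin{aligned}A\,{:}\textstyle\prod_i\phi_{j_i}{:}&=\textstyle\sum_i(A\phi_{j_i})\,{:}\prod_{i'\ne i}\phi_{j_{i'}}{:}\,,\\ \phi_l\,{:}\textstyle\prod_i\phi_{j_i}{:}&=\textstyle{:}\phi_l\prod_i\phi_{j_i}{:}+\sum_i\mathbf 1_{j_i=l}\,{:}\prod_{i'\ne i}\phi_{j_{i'}}{:}\,.\end{aligned}\tag{3.5}$$
We call the last terms *contractions*.

Consider a sum
$$M^{-1/2}\epsilon^{(n-1)/2}\sum_j\varphi(j)\,b^1_{j_1}\cdots b^r_{j_r}\,{:}\phi_{j_{r+1}}\cdots\phi_{j_n}{:}\tag{3.6}$$
where the $b^i$ are centred local observables, and $\varphi$ is bounded and supported on diameters $O(1/\epsilon)$. Group the $n$ factors into clusters, joining two factors when their supports are within distance two. Expand each cluster into its mean and monomials.

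**Lemma 3.4.** *The part of (3.6) with $n_1\ge1$ non-constant clusters and $n_0$ constant clusters is $\epsilon^{(n-n_1-2n_0)/2}\mathcal R$. Each constant cluster consisting only of Wick factors contributes a further factor $O(\gamma)$. In particular, (3.6) is tame.*

*Proof.* There are $O(M\epsilon^{1-n_1})$ monomials. Summing over the positions of the constant clusters, each monomial has coefficient $O(M^{-1/2}\epsilon^{(n-1)/2-n_0})$. This gives the stated order. The extra factor comes from $\mathbb E\mathsf H_r(\phi_l)=O(\gamma)$. A cluster with nonzero mean has at least two factors, so the exponent is nonnegative. ∎

For $f\in C_c^\infty(X_n)$, $n\ge2$, and a centred local observable $b$, put
$$[f]^I=M^{-1/2}\epsilon^{(n-1)/2}\sum_j(-1)^{\sum_{i\in I}j_i}\,\mathrm e^{\mathrm i\kappa\bar\jmath}f(\epsilon j)\,{:}\phi_{j_1}\cdots\phi_{j_n}{:},$$
$$[f\,|\,b]=M^{-1/2}\epsilon^{(n-1)/2}\sum_j\mathrm e^{\mathrm i\kappa\bar\jmath}f(\epsilon j)\,b_{j_1}\,{:}\phi_{j_2}\cdots\phi_{j_n}{:},$$
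and write $[f]=[f]^\emptyset$. All these sequences are tame. Shifting the index of $b$ changes $[f|b]$ by $\epsilon\mathcal R$.

**Lemma 3.5.** *Under (H1) and (H3):*

(a) $\mathcal G([f]^I)=\int f\,(G_n^I+z_n^I)+o(1)$.

(b) *If $b$ is a sum of monomials with at least two sites each, then $[f|b]\approx0$.*

(c) $\epsilon^{-2}\mathcal S[f]^I=4\nu[\Delta f]^I+\epsilon^{1/2}\mathcal R$.

(d) $\epsilon^{-1/2}\langle\hat J,[f]\rangle\to2f(0)\mathbf 1_{n=2}$.

*Proof.* (a) By Lemma 3.4, up to $\epsilon^{1/2}\mathcal R$ only separated indices contribute, and $\phi$ may be replaced by $\bar\eta$. By (3.2), $\mathcal G$ of the result is a Riemann sum of $fK$. The Riemann sum of $f$ has error $O(\epsilon)$, and $\epsilon z_\pi\to0$. Now apply Lemma 3.2.

(b) The part in which $b$ forms a cluster alone is pinned. A cluster consisting of $b$ and one Wick factor has mean zero. All other parts are $\epsilon^{1/2}\mathcal R$.

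(c) The operator $\mathcal S$ acts on the coefficient $\varphi(j)=\mathrm e^{\mathrm i\kappa\bar\jmath}f(\epsilon j)$ by $\nu\sum_l(\varphi(\sigma_lj)-\varphi(j))$, and it preserves parities. For separated indices this equals $4\nu\epsilon^2\mathrm e^{\mathrm i\kappa\bar\jmath}\Delta f+O(\epsilon^3)$. For all other tuples it is $O(\epsilon^2)$, since each index moves by $+2$ and $-2$ at equal rates. By Lemma 3.4, those tuples contribute $\epsilon^{5/2}\mathcal R$.

(d) Only monomials on two adjacent sites contribute. For $n=2$ they give the stated limit, because $\mathbb E\xi_j\phi_j\to1$. For $n\ge3$ their coefficients are $O(M^{-1/2}\epsilon)$, by the count in Lemma 3.4. ∎

## 4 Limit of the kernels: proof of Proposition 3.1

We test (H2) against Wick polynomials and show that the limit is (2.1). Let $\mathbf e_i$ denote the unit vectors. We use the exact identity
$$\sum_j\varphi(j)\sum_i(\phi_{j_i+1}-\phi_{j_i-1})\,{:}\!\prod_{i'\ne i}\!\phi_{j_{i'}}{:}=-\sum_j\sum_i\big(\varphi(j+\mathbf e_i)-\varphi(j-\mathbf e_i)\big)\,{:}\!\prod_{i'}\!\phi_{j_{i'}}{:}\,.\tag{4.1}$$
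It follows from (3.5) and summation by parts. The contractions cancel because they are antisymmetric in the two contracted indices.

### 4.1 Decoupling of the two sound modes

**Lemma 4.1.** *If $\emptyset\ne I\ne\{1,\dots,n\}$, then $G^I_n$ is constant.*

*Proof.* Take $\phi=\bar\eta$, and use (3.1) with $\xi=\bar\eta+O(\gamma)$. In (4.1), the difference in direction $i$ changes sign when $i\in I$. Since $\sum_i\partial_if=0$, we get
$$A[f]^I=4\epsilon\Big[\sum_{i\in I}\partial_if\Big]^I+\epsilon^{3/2}\mathcal R.$$
By (H2) and Lemma 3.5(c), $\langle h,A[f]^I\rangle=O(\epsilon^2)$. Lemma 3.5(a) then gives $\sum_{i\in I}\partial_iG^I_n=0$.

So $\nabla G_n^I$ is invariant under translation in a nonzero direction of $X_n$. As it lies in $L^2$, it vanishes. ∎

From now on $f$ is symmetric and
$$\phi=\bar\eta+\alpha\gamma e.$$
This is the combination of conserved densities that carries sound. By (3.1),
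$$A\phi_j=\xi_{j+1}-\xi_{j-1}+\alpha\gamma(J_j-J_{j-1}).\tag{4.2}$$

### 4.2 Evaluation of the quadratic terms

**Lemma 4.2.** *We have*
$$\mathcal G\big(\epsilon^{-1/2}[\partial_1f\,|\,\phi_j\phi_{j+1}]\big)\to B_n(f,G_{n+1})-(n-1)B_{n-1}(G_{n-1},f),$$
$$\epsilon^{-1/2}[\partial_1f\,|\,(-1)^j\phi_j\phi_{j+2}]\approx0 .$$

*Proof.* Apply (3.5) to both factors of the pair. This gives terms with zero, one or two contractions.

*No contraction.* This term is $\epsilon^{-1}$ times a sum of the form (3.6) with $n+1$ Wick factors, two of which are tied together.

Consider first the part in which the pair and the other indices are all separated. Here $\phi$ may be replaced by $\bar\eta$, at the cost of a pinned sequence. Then $\mathcal G$ is a Riemann sum of $\partial_1f$ times the restriction of $K$ to the pair.

For the pair $\phi_j\phi_{j+1}$ the two parities are opposite. By Lemma 3.2 the limit is $B_n(f,G_{n+1}^\emptyset-G_{n+1}^{\{1,2\}})$. For the staggered pair it is $B_n(f,G_{n+1}^{\{1\}}+G_{n+1}^{\{2\}})$. The constants $z_\pi$ drop out because $\int\partial_1f=0$. Since $n+1\ge3$, Lemma 4.1 removes every term except $B_n(f,G_{n+1})$.

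By Lemma 3.4 all other parts are tame, even with the prefactor $\epsilon^{-1}$. They are pinned unless a site of the pair is replaced by its mean, and in that case they carry an extra factor $\gamma$. In both cases they are $\approx0$.

*One contraction.* These terms equal $2(n-1)[\operatorname{tr}\partial_1f]^I+\epsilon\mathcal R$. Here $I=\emptyset$ for the first pair and $I=\{1\}$ for the staggered pair. By symmetry, $\operatorname{tr}\partial_1f=\frac12\partial_1\operatorname{tr}f$, which vanishes for $n=2$.

For $n\ge3$, Lemma 3.5(a) gives the limit $(n-1)\int(\partial_1\operatorname{tr}f)\,G^I_{n-1}$. For $I=\emptyset$ this equals $-(n-1)B_{n-1}(G_{n-1},f)$. For $I=\{1\}$ it vanishes by Lemma 4.1.

*Two contractions.* For $n=3$ the term is a constant. For $n\ge4$ it has the form (3.6) with $n-3$ factors. Its coefficient is a Riemann sum in $x$, possibly alternating, of
$$(\partial_1f)(x,x,x,\dots)=\tfrac13\partial_x\big(f(x,x,x,\dots)\big).$$
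This sum is $O(\epsilon)$, so the term is $\epsilon\mathcal R$. ∎

### 4.3 Elimination of the fast variables

Let $v_j=\xi_j\bar\eta_j-1$. For odd $j$ we have $\xi=\bar\eta+\alpha\gamma(\eta^2-1)+O(\gamma^2)$, and for even $j$ we have $\xi=\bar\eta$. In both cases $2e$ and $v$ equal $\eta^2-1+O(\gamma)$. Therefore
$$\xi_j-\phi_j=-\tfrac12\alpha\gamma(-1)^jv_j+\gamma^2\rho_j,\tag{4.3}$$
where $\rho$ is a centred site observable.

The potentials $V_j$ are invariant under $(\eta,\gamma)\mapsto(-\eta,-\gamma)$. Under this map $\xi,\phi$ are odd and $v$ is even. So the leading term of $\rho$ is an odd polynomial of degree at most three:
$$\rho_j=s_j\phi_j+s'_j\tilde{\mathsf H}_{3,j}+O(\gamma).\tag{4.4}$$
Here $s,s'$ are 2-periodic sequences of constants, and $\tilde{\mathsf H}_{r,j}$ denotes $\mathsf H_r(\bar\eta_j)$ minus its mean.

The noise conserves the sums of $v_j$ and $\tilde{\mathsf H}_{r,j}$ over each sublattice, so these terms must be removed using the Hamiltonian flow. For $r\ge2$, (3.1) gives
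$$\begin{aligned}A\big(\mathsf H_{r-1}(\bar\eta_j)\bar\eta_{j+1}\big)={}&\mathsf H'_{r-1}(\bar\eta_j)-\xi_j\mathsf H_{r-1}(\bar\eta_j)\\&+\mathsf H'_{r-1}(\bar\eta_j)(v_{j+1}-\xi_{j-1}\bar\eta_{j+1})+\mathsf H_{r-1}(\bar\eta_j)\xi_{j+2}.\end{aligned}$$
That is,
$$A(\bar\eta_j\bar\eta_{j+1})=v_{j+1}-v_j+\bar\eta_j\xi_{j+2}-\xi_{j-1}\bar\eta_{j+1},\tag{4.5}$$
and, for $r\ge3$,
$$A\big(\mathsf H_{r-1}(\bar\eta_j)\bar\eta_{j+1}\big)=-\tilde{\mathsf H}_{r,j}+(\text{monomials with at least two sites})+O(\gamma).\tag{4.6}$$

**Lemma 4.3.** *We have $\epsilon^{-1/2}[\partial_1f\,|\,(-1)^jv_j]\approx0$ and $[\partial_1f\,|\,\rho]\approx0$.*

*Proof.* Let $b_j=s_j\mathsf H_{r-1}(\bar\eta_j)\bar\eta_{j+1}$ with $s$ 2-periodic, and let $F=[\partial_1f|b]$. By (4.2), $A\phi$ is the discrete gradient of a centred local observable. Summation by parts and Lemma 3.4 give $AF=[\partial_1f|Ab]+\epsilon\mathcal R$.

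By (H2), $\langle h,LF\rangle=O(\epsilon^2)$. Also $|\langle h,\mathcal SF\rangle|\le\mathcal D(h)^{1/2}\mathcal D(F)^{1/2}=O(\epsilon^{3/2})$. With Lemma 3.3 this yields
$$\epsilon^{-1/2}[\partial_1f\,|\,Ab]\approx0.\tag{4.7}$$

Take $r=2$ and $s_j=(-1)^j$. After shifting indices, (4.5) turns $Ab$ into
$$-2(-1)^jv_j+2(-1)^j\phi_j\phi_{j+2}+\gamma\cdot(\text{two-site monomials}).$$
The first claim now follows from (4.7), Lemma 4.2 and Lemma 3.5(b).

For the second claim use (4.4). The term with $\tilde{\mathsf H}_3$ is $\approx0$ by (4.6), (4.7) and Lemma 3.5(b).

By (3.5), the linear term is a combination of $[\partial_1f]$, $[\partial_1f]^{\{1\}}$ and contractions. The first vanishes, by symmetry and $\sum_i\partial_if=0$. The second is $\approx0$ by Lemmas 3.5(a) and 4.1. The contractions are constants for $n=2$. For $n\ge3$ their coefficients are Riemann sums, possibly alternating, of $\frac12\partial_x(f(x,x,\dots))$, so they are $\epsilon\mathcal R$. ∎

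### 4.4 Conclusion

Insert (4.2) and (4.3) into (3.5), and sum by parts. For the linear part use (4.1) and $\sum_i\partial_if=0$. This gives
$$\begin{aligned}\epsilon^{-2}A[f]={}&-2\mathrm i\omega[f]-\frac{n\alpha\gamma}\epsilon[\partial_1f\,|\,J]\\&+\frac{n\alpha\gamma}\epsilon[\partial_1f\,|\,(-1)^jv_j]-\frac{2n\gamma^2}\epsilon[\partial_1f\,|\,\rho]+\epsilon^{1/2}\mathcal R .\end{aligned}$$
The second line is $\approx0$ by Lemmas 3.3 and 4.3. The difference $J_j-\phi_j\phi_{j+1}$ is $\gamma$ times a sum of two-site monomials. By Lemma 3.5(b) we may therefore replace $J$ by $\phi_j\phi_{j+1}$.

Now apply (H2) to $F=[f]$, divide by $\epsilon^{5/2}$, and use Lemmas 3.5 and 4.2:
$$\begin{aligned}(\zeta+2\mathrm i\omega)\!\int f(G_n+z_n)&+4\nu\!\int\nabla f\cdot\nabla G_n+n\beta B_n(f,G_{n+1})\\&-n(n-1)\beta B_{n-1}(G_{n-1},f)=2cf(0)\mathbf 1_{n=2}+o(1).\end{aligned}$$
Choosing $\int f\ne0$ shows that $z_n$ converges. We absorb its limit into $G_n$, which does not change the other terms. Then $(G_n)$ is an admissible solution of (2.1) with the source multiplied by $c$. By Proposition 2.2, $G_2(0)=cm$.

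For $n=2$ and $b^1=b^2=\bar\eta$, the relation $\Theta h=\chi h$ reads
$$\overline{K(j_1,j_2)}=\chi\,(-1)^{j_1+j_2}K(-j_1,-j_2).$$
Hence $G_2^{\{1,2\}}(0)+z_2^{\{1,2\}}\to\chi\,\overline{cm}$.

Finally, $\hat J$ differs from the Fourier transform of $\bar\eta_j\bar\eta_{j+1}$ by $\gamma$ times a pinned sequence. Therefore
$$\epsilon^{-1}\langle h,\hat J\rangle=\frac1M\sum_jK(j,j+1)+o(1)\longrightarrow cm-\chi\,\overline{cm}.\qquad∎$$

## 5 Limit of the energy correlation

### 5.1 Proof of Theorem 1.2

Since $\Phi(-k,t)=\overline{\Phi(k,t)}$, we may assume $k>0$. Take $\omega=1$ and $\kappa=\epsilon^2=k/2$. Then $\epsilon M\to\infty$, $\beta=2^{1/4}\alpha\sqrt\tau$, and $\hat e$ is proportional to $E_k$. We have $\|\hat e\|^2\to\frac12$, $\hat J\perp\hat e$, $\Theta\hat e=\hat e$, and
$$A\hat e=(1-\mathrm e^{\mathrm i\kappa})\hat J,\qquad\mathcal S\hat e=-2\nu(1-\cos2\kappa)\,\hat e.\tag{5.1}$$
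Fix $w>0$, put $\lambda=w\epsilon^3$, and write
$$g=\lambda(\lambda-L^*)^{-1}\hat e=a\hat e+h,\qquad h\perp\hat e.$$
Then $a=\lambda\int_0^\infty\mathrm e^{-\lambda t}\Phi(k,t)\,\mathrm dt$. It is real because $\Theta g=g$, and $|a|\le1$. Pass to a subsequence on which it converges.

*Verification of (H1) and (H2).* We have $\|g\|\le\|\hat e\|$ and $\lambda\|g\|^2+\mathcal D(g)=\lambda a\|\hat e\|^2$. This gives (H1) with $\chi=1$. Next,
$$\langle h,LF\rangle=\lambda\langle g-\hat e,F\rangle-a\langle L^*\hat e,F\rangle.$$
By (5.1), this gives (H2) with $\zeta=0$ and $c_\epsilon=-\mathrm ia$.

*Verification of (H3).* Up to $O(\gamma)$, a centred site observable is a finite sum of terms $s_j\tilde{\mathsf H}_{r,j}$, with $r\ge1$ and $s$ 2-periodic. We treat each degree in turn.

Let $b_j=s_j\mathsf H_{r-1}(\bar\eta_j)\bar\eta_{j+1}$. By (H1) and (H2), $\langle h,A\hat b\rangle=O(\epsilon^{3/2})$. Monomials with at least two sites are negligible by Lemma 3.3. So (4.6) settles $r\ge3$, and (4.5) settles $r=2$ with $s_j=(-1)^j$. The case $r=2$, $s_j=1$ follows from $h\perp\hat e$.

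For $r=1$, take $b_j=s_{j+1}\bar\eta_j$. Then $A\hat b=-2\mathrm i\sin\kappa\;\widehat{s\xi}$, $\|\mathcal S\hat b\|=O(\epsilon^4)$ and $\langle\hat J,\hat b\rangle=0$. By (H2), $\langle h,\widehat{s\xi}\rangle=O(\epsilon)$. This proves (H3).

*The limit.* Proposition 3.1 gives $\epsilon^{-1}\langle h,\hat J\rangle=-2\mathrm ia\operatorname{Re}m+o(1)$, where $m=m(2\mathrm i;4\nu,\beta)$. Insert this and (5.1) into $\langle g,(\lambda-L)\hat e\rangle=\lambda\|\hat e\|^2$, and divide by $\epsilon^3$. We obtain
$$a\longrightarrow\frac w{w+4\operatorname{Re}m}.\tag{5.2}$$
Thus the Laplace transforms of $t\mapsto\Phi(k,t\epsilon^{-3})$ converge to that of $\mathrm e^{-4t\operatorname{Re}m}$.

It remains to prove equicontinuity. We have $\|g-\hat e\|^2\le2(1-a)\|\hat e\|^2$ and $\|L^*g\|\le2\lambda\|\hat e\|$. Hence
$$|\Phi(k,t\epsilon^{-3})-\Phi(k,t'\epsilon^{-3})|\le2\sqrt{2(1-a)}+2w|t-t'|.$$
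By (5.2), the first term is small in the limit when $w$ is large. The Arzelà–Ascoli theorem and uniqueness of Laplace transforms give locally uniform convergence.

Finally, (2.3) gives $4\epsilon^3\,m(2\mathrm i;4\nu,\beta)=\frac12k^{3/2}\,m(\mathrm i;\nu,\alpha\sqrt{\tau/8})$. ∎

### 5.2 Proof of Theorem 1.3

Take $\omega=0$ and $\epsilon=\sqrt\lambda$, so that $\beta=\alpha\sqrt\tau$. Since $\sum_jJ_j=-2\mathcal J/T$, we have $\Lambda(\lambda)=\frac12\langle\hat J,(\lambda-L)^{-1}\hat J\rangle$. Put $h=\epsilon^2(\lambda-L^*)^{-1}\hat J$. Then
$$\epsilon^{-1}\|h\|^2+\epsilon^{-3}\mathcal D(h)=\epsilon^{-1}\langle h,\hat J\rangle=2\sqrt\lambda\,\Lambda(\lambda).$$
By (3.4), the left side is at most a constant times its own square root, so it is bounded.

This gives (H1) with $\chi=-1$, because $\Theta\hat J=-\hat J$. It also gives $\|h\|\to0$, and hence (H3). Condition (H2) holds exactly with $\zeta=c=1$.

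Proposition 3.1 now gives $\sqrt\lambda\,\Lambda(\lambda)\to m(1;4\nu,\beta)$, which is real by (1.1). By (2.3) it equals $\frac12m(1;\nu,\beta/\sqrt8)$. ∎

### 5.3 Proof of Corollary 1.4

Apply Theorem 1.2 with $\tau=|q|^{-1/2}$ and use (2.4). This gives the formula for $\psi$. In the same way, Theorem 1.3 gives $T\Lambda(\zeta T^2)\to\frac12m(\zeta;\nu,\alpha/\sqrt8)$.

The asymptotics follow from Proposition 1.1, using $|\alpha/\sqrt8|^{-2/3}=2|\alpha|^{-2/3}$ and $\operatorname{Re}\mathrm i^{-1/3}=\sqrt3/2$. ∎

## Appendix A: Identification with the KPZ equation

Both (1.1) and $U_2(0)$ obey the scaling relations (2.3), so we may take $D=\beta=\frac12$. Then $u=\partial_x\mathcal H$, where $\mathcal H$ solves the KPZ equation from a two-sided Brownian motion with $\mathcal H(0,0)=0$. We use three published results.

**(K1)** [2, 9] The symmetric probability measure $S_t$ equals $\frac12\partial_x^2\operatorname{Var}\mathcal H(t,x)$. It is the weak limit of the rescaled two-point function of the weakly asymmetric exclusion process at density $\frac12$. For $1<r<3$ and large $t$, $\int|x|^rS_t(\mathrm dx)\le C_rt^{2r/3}$.

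**(K2)** [10] As $t\to\infty$, the variable $\big(\mathcal H(t,(\sqrt2t)^{2/3}x)+t/24\big)/(t/2)^{1/3}$ converges in law to a shifted Baik–Rains variable. Its variance $g_{\rm sc}(x)$ is the function that defines $f_{\rm KPZ}=g_{\rm sc}''/4$ [21].

**(K3)** [12] Both tails of $(\mathcal H(t,0)+t/24)/t^{1/3}$ decay at least exponentially, uniformly in $t\ge1$.

**Lemma A.1.** *The integral in (1.1) converges, and (1.1) holds with $m=U_2(0)$.*

*Proof.* By analyticity we may take $\zeta>0$. Consider the exclusion process on $\mathbb Z_M$ at density $\frac12$, with jump rates $D\pm\beta\epsilon^{1/2}$ and spins $\eta_j=\pm1$. Write its generator as $L=\mathcal S+A$, where $\mathcal S$ is symmetric nearest-neighbour exchange at rate $D$. Put $\eta_B=\prod_{j\in B}\eta_j$ and $J_j=\eta_j\eta_{j+1}$. Then
$$A\sum_B\varphi(B)\eta_B=\beta\epsilon^{1/2}\sum_j\sum_{B\not\ni j,j+1}\big(\varphi(B\cup\{j\})-\varphi(B\cup\{j+1\})\big)\,\eta_B\,(J_j-1).\tag{A.1}$$
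In particular, $A\hat\eta=\beta\epsilon^{1/2}(1-\mathrm e^{\mathrm i\kappa})\hat J$.

Take $\kappa=\theta\epsilon$ and $\lambda=\zeta\epsilon^2$, and write $\lambda(\lambda-L^*)^{-1}\hat\eta=a\hat\eta+h$ with $h\perp\hat\eta$. The number $a$ is real by reflection and particle–hole symmetry. By (K1) and finite speed of propagation, we can let $\theta,\epsilon\to0$ and $\epsilon M\to\infty$ in such a way that
$$a=\zeta\int_0^\infty\mathrm e^{-\zeta t}\int\cos(\theta x)\,S_t(\mathrm dx)\,\mathrm dt+o(\theta^2).$$
By Fatou's lemma and $1-\cos y\le y^2/2$, the quantity $\theta^{-2}\zeta(1-a)$ then tends to the right side of (1.1), whether finite or not.

Define $K$ by (3.2) with $b^i=\eta$, multiplied by $\epsilon^{1/2}/\theta$. No parity classes are needed. Testing the resolvent equation against $\hat\eta$ gives
$$\theta^{-2}\zeta(1-a)=aD\,(1+o(1))+\mathrm i\beta K(0,1)\,(1+o(1)).\tag{A.2}$$
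Put $Y=\theta^{-2}\big(\zeta\|h\|^2+\epsilon^{-2}\mathcal D(h)\big)$. The energy identity gives $Y\le\theta^{-2}\zeta(1-a)$. As in (3.4), $|K(0,1)|\le C\sqrt Y$. So $Y$ is bounded and $a\to1$. As in Section 3.2, along a subsequence the kernels and their traces converge to an admissible sequence $(G_n)$.

For symmetric $f$, let $F=M^{-1/2}\epsilon^{(n-1)/2}\sum\mathrm e^{\mathrm i\kappa\bar\jmath}f(\epsilon j)\,\eta_{j_1}\cdots\eta_{j_n}$, summed over distinct indices. Then
$$\langle h,(\lambda-L)F\rangle=a\langle L^*\hat\eta,F\rangle=\theta\epsilon^2\big(-2\mathrm i\beta f(0)\mathbf 1_{n=2}+o(1)\big).$$
Divide by $\theta\epsilon^2$ and evaluate the left side term by term.

- The part $\lambda-\mathcal S$ converges to $\zeta\int fG_n+D\int\nabla f\cdot\nabla G_n$, as in Lemma 3.5(c).
- The part of $-A$ containing $J_j$ in (A.1) converges to $n\beta B_n(f,G_{n+1})$.
- In the remaining part of $-A$, the sum over $j$ telescopes. For separated $B$ it gives $\beta\epsilon^{1/2}\sum_{i\in B}\big(\varphi(B\cup\{i+1\})-\varphi(B\cup\{i-1\})\big)$. Other sets $B$ have coefficients of the same order and vanishing volume. For $n\geq3$ the limit is $2n(n-1)\beta\int(\operatorname{tr}\partial_1f)\,G_{n-1}=-n(n-1)\beta B_{n-1}(G_{n-1},f)$. For $n=2$ the term is orthogonal to $h$.

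Thus $G=-\mathrm i\beta U$ by Proposition 2.2, and (A.2) converges to $D+\beta^2U_2(0)$. ∎

**Lemma A.2.** *The asymptotic formula (1.2) holds as $\zeta\downarrow0$ along the real axis.*

*Proof.* The spatial increments of $\mathcal H(t,\cdot)$ are Brownian. So (K3) gives uniform integrability of the squares of the variables in (K2), locally uniformly in $x$. Their variances therefore converge to $g_{\rm sc}(x)$ and are locally bounded.

By (K1), the measure $S_t$ rescaled by $(\sqrt2t)^{2/3}$ converges to $f_{\rm KPZ}$ in the sense of distributions. The moment bound with $r=5/2$ gives convergence of the second moment as well. Hence
$$\sigma^2(t)\sim(\sqrt2t)^{4/3}\mu_2=4|\beta|^{4/3}\mu_2\,t^{4/3}.$$
Inserting this into (1.1) gives $\beta^2m\sim2\Gamma(\frac73)\,\mu_2\,|\beta|^{4/3}\zeta^{-1/3}$. ∎
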